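\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\newenvironment{proof}{\par\noindent{\bf Proof.} }{\hfill$\diamond$\par\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\M}{\widetilde M}
\newcommand{\HS}{{\rm HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}

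\title{\bf Noncommutative Bloch theory for hyperbolic groups\\ and arbitrary multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the range of the trace on exponentially localized projections in the twisted group $C^*$-algebra of a word hyperbolic group, for every multiplier. We combine these bounds with an analytic continuation of the resolvent to show that a self-adjoint elliptic operator commuting with a cocompact projective action of such a group never has Cantor spectrum. This disproves the \emph{Generalized Ten Dry Martini} conjecture of Marcolli and Mathai. Outside a closed set of measure zero, the spectrum is a locally finite union of bands and is purely absolutely continuous.
\end{abstract}

\section*{Introduction}

This paper shows that a projectively periodic self-adjoint elliptic operator cannot have Cantor spectrum when its group of periods is word hyperbolic. There is no condition on the multiplier, on the dimension or on the order of the operator.

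Let $\Gamma$ be a non-elementary word hyperbolic group, possibly with torsion, and let $\sigma$ be a multiplier on $\Gamma$. Call $\sigma$ \emph{rational} if its class in $H^2(\Gamma,U(1))$ has finite order. Marcolli and Mathai \cite{MM}, extending \cite{CHMM}, computed the range of the canonical trace on $K_0(C^*_r(\Gamma,\sigma))$ for cocompact Fuchsian groups and for the fundamental groups of closed real and complex hyperbolic spin four-manifolds, when the Dixmier--Douady class of $\sigma$ vanishes. For rational $\sigma$ this range is discrete. The Kadison constant is then positive, and by \cite{BS} the associated elliptic operators have band spectrum. In particular no part of the spectrum is a Cantor set. Mathai \cite{Ma} extended this to further torsion-free groups, still for rational multipliers.

For irrational multipliers, Conjecture 2 of \cite{MM} predicts that some invariant elliptic operator on the hyperbolic plane does have Cantor spectrum. The discrete Euclidean analogue is true \cite{AJ}. The Kadison constant gives no information here: for a surface group with an irrational multiplier the range of the trace is dense, and the strict comparison theorem of \cite{RTV} produces projections of arbitrarily small trace.

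We replace the Kadison constant by two estimates that take the decay of a projection $P=\sum P_gu_g$ into account and hold for every $\sigma$. In Section 2 we prove that, for each $\kappa>0$,
$$
\inf\Big\{\tr P\ :\ P\neq0,\ \sum_g e^{2\kappa|g|}\|P_g\|_\HS^2<\infty\Big\}>0,
$$
and that, among exponentially localized projections with any rate of decay,
$$
\#\Big\{\tr P\ :\ \sum_g(1+|g|)\|P_g\|_\HS^2\le B\Big\}\le C(1+B)^C .
$$

In Section 3 we turn to a self-adjoint elliptic operator $D$ that commutes with a cocompact $(\Gamma,\bar\sigma)$-action. The main result, Theorem \ref{main}, says that
\begin{itemize}
\item outside a closed set $\Sigma\subset\R$ of measure zero, the spectrum of $D$ is a locally finite union of nondegenerate intervals and is purely absolutely continuous;
\item between any two gaps, the spectrum is either finite or contains an interval.
\end{itemize}
The second statement removes the hypotheses of rationality, dimension, spin and vanishing Dixmier--Douady class from the exclusion of Cantor spectrum in \cite{MM}, and it disproves the conjecture. To my knowledge the absolute continuity is new even for the trivial multiplier. One conclusion of the rational theory is not recovered in full: for irrational $\sigma$ we do not exclude that gaps accumulate at points of $\Sigma$.

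The first statement comes from a quadratic equation for the resolvent kernel. On trees the corresponding equations are algebraic, see \cite{Ao,ABS}. The idea of cutting a Green function at the middle of a geodesic also underlies Ancona's inequalities for random walks, see \cite{Go}. Our equation needs no positivity, and it is Fredholm. It rules out Cantor sets of positive measure. The two trace estimates then rule out Cantor sets of measure zero.

\section{Preliminaries}

The letter $C$ denotes constants that may change from line to line.

\subsection{Hyperbolic groups}

For a metric $d$ on $\Gamma$ write $(x|y)_m=\frac12(d(x,m)+d(y,m)-d(x,y))$. By \cite{BHM} and \cite{NS}, a suitable multiple of a Green metric is left invariant, quasi-isometric to the word metrics, strongly hyperbolic and roughly geodesic. We fix such a metric. The last two properties mean the following.
\begin{itemize}
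\item[(G1)] $|e^{-(x|z)_m}-e^{-(y|z)_m}|\le e^{-(x|y)_m}$. In particular $(x|z)_m\ge\min\{(x|y)_m,(y|z)_m\}-\log2$.
\item[(G2)] There is $\rho_0$ such that, whenever $0\le t\le d(x,y)$, some $m$ satisfies $|d(x,m)-t|\le\rho_0$ and $(x|y)_m\le\rho_0$.
\end{itemize}
After enlarging $\rho_0$ we have two standard consequences.
\begin{itemize}
\item[(G3)] For any $x,y,t,\rho$, at most $C_\rho$ points $m$ satisfy $|d(x,m)-t|\le\rho$ and $(x|y)_m\le\rho$.
\item[(G4)] Every triple $(x,y,z)$ has a \emph{centre}, that is, a point $m$ with $(x|y)_m,(y|z)_m,(x|z)_m\le\rho_0$.
\end{itemize}
Put $|g|=d(e,g)$ and $S_r=\{g:r\le|g|<r+1\}$ for $r=0,1,\dots$. By the rapid decay property \cite{Jo,Ha} there is $s\geq 0$ such that
\begin{equation}\label{RD}
\|f*f'\|_2+\|f'*f\|_2\le C(1+r)^s\|f\|_2\|f'\|_2\qquad\text{if $f$ is supported in $S_r$.}
\end{equation}

\subsection{Twisted algebras and localized operators}

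Let $\cH$ be a separable Hilbert space. We realize $a=\sum a_gu_g\in W^*(\Gamma,\sigma)\otimes B(\cH)$ on $\ell^2(\Gamma,\cH)$ by the kernel
$$
a(x,y)=\sigma(x,x^{-1}y)\,a_{x^{-1}y}.
$$
The canonical trace is $\tr a=\Tr a_e$. The coefficients of a product are dominated in norm by the untwisted convolution of the norms, so \eqref{RD} applies to every $\sigma$. Define
$$
\|a\|_\kappa^2=\sum_ge^{2\kappa|g|}\|a_g\|_\HS^2,\qquad \cE(a)=\sum_g(1+|g|)\|a_g\|_\HS^2 .
$$
Thus $\|a\|_0^2=\tr(a^*a)$. We call $\cE(a)$ the \emph{energy} of $a$. Let $\cS$ be the set of \emph{localized} elements, those with $\|a\|_\kappa<\infty$ for some $\kappa>0$. By \eqref{RD} it is a dense $*$-subalgebra of $C^*_r(\Gamma,\sigma)\otimes\cK(\cH)$. It is the union of the Banach algebras $\cS_\kappa$ defined by the $\ell^2$-norms with weights $(1+|g|)^{s+1}e^{\kappa|g|}$.

Suppose that $e^{\kappa_0|g|}\|a_g\|$ is square summable for some $\kappa_0>0$, and put $\phi_n(x)=\min(|x|,n)$. By \eqref{RD}, $\|e^{\kappa\phi_n}ae^{-\kappa\phi_n}-a\|\to0$ as $\kappa\to0$, uniformly in $n$. So if $1+a$ is invertible, then for small $\kappa$
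\begin{equation}\label{CT}
\sup_n\|e^{\kappa\phi_n}(1+a)^{-1}e^{-\kappa\phi_n}\|\le C,\qquad\text{whence}\qquad \|(1+a)^{-1}b\|_\kappa\le C\|b\|_\kappa .
\end{equation}
This is the argument of Combes and Thomas \cite{CT}. It shows that $\cS$ is closed under holomorphic functional calculus, so that $K_0(\cS)=K_0(C^*_r(\Gamma,\sigma))$.

\subsection{Projectively periodic elliptic operators}\label{setting}

Let $\Gamma$ act effectively, properly, cocompactly and isometrically on a connected Riemannian manifold $\M$. An example is the universal cover of a compact good orbifold with fundamental group $\Gamma$. A \emph{$(\Gamma,\bar\sigma)$-action} on a Hermitian vector bundle over $\M$ consists of smooth unitary bundle maps $T_g$ covering $g$, with $T_gT_h=\bar\sigma(g,h)T_{gh}$.

Let $D$ be a self-adjoint elliptic differential operator of positive order, with smooth coefficients, that commutes with all $T_g$. Choose a relatively compact fundamental domain $\cF$ and let $\cH$ be the space of $L^2$ sections over $\cF$. The map $\xi\mapsto\sum T_x\xi(x)$ identifies $\ell^2(\Gamma,\cH)$ with the $L^2$ sections over $\M$, and the operators commuting with the $T_g$ become kernels as above.

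Write $R(z)=(D-z)^{-1}$, let $P_A$ be the spectral projection of a Borel set $A$, and put $\nu(A)=\tr P_A$. The trace is faithful, so $\nu$ has support $\spec(D)$. An \emph{isolated part} of the spectrum is a compact, relatively open subset of it.

\begin{lemma}\label{ell}
{\rm(a)} For large $\Lambda>0$ the operator $G=R(i\Lambda)$ has compact coefficients and $\sum e^{2|g|}\|G_g\|<\infty$. For large $k$ the operator $1_\cF G^k$ is of trace class, and $\int(1+|\lambda|)^{-k}d\nu<\infty$.

{\rm(b)} If $K$ is an isolated part, then $P_K\in\cS$. There are $\kappa>0$ and a contour $\cC$ around $K$ such that $\|p(D)P_K\|_\kappa\le C\sup_\cC|p|$ for all polynomials $p$.
\end{lemma}

\begin{proof}
(a) By periodicity the local elliptic estimates are uniform over $\M$. Let $\phi$ be a bounded smooth function with bounded derivatives. Then $e^{t\phi}De^{-t\phi}-D$ has lower order than $D$. Its product with $R(i\Lambda)$ therefore has norm at most $\frac12$ once $\Lambda$ is large in terms of $t$ and of the bounds on the derivatives. Taking smoothed versions of $\phi_n$ gives $\|G_g\|\le Ce^{-t|g|}$, with $t$ as large as we please. The other claims follow from elliptic regularity and Rellich's theorem.

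(b) Let $\cC$ enclose $K$ and no other spectrum. We have $R(z)=(1-(z-i\Lambda)G)^{-1}G$, so both bounds in \eqref{CT} hold for $R(z)$, uniformly on $\cC$. By integration they hold for $p(D)P_K$ with the constant $C\sup_\cC|p|$. It remains to see that $\|P_K\|_{\kappa/2}<\infty$. Since $1_\cF P_K$ is of trace class, this follows from
$$
\Tr(1_\cF P_Ke^{\kappa\phi_n}P_K1_\cF)\le\|1_\cF P_K\|_{\rm trace}\,\|e^{\kappa\phi_n}P_Ke^{-\kappa\phi_n}\|\le C .
$$
Now replace $\kappa$ by $\kappa/2$.
\end{proof}

\subsection{Straightening of cocycles}

A \emph{cochain} of degree $k$ is an invariant alternating function $\Gamma^{k+1}\to\R$. Let $V$ be the space of finitely supported functions on $\Gamma$ with sum zero, and put $v_{xy}=\delta_y-\delta_x$. A cocycle is the same thing as an invariant alternating $k$-linear form on $V$, through
$$
c(x_0,\dots,x_k)=c(v_{x_0x_1},\dots,v_{x_{k-1}x_k}).
$$
Bounded cocycles correspond to forms that are bounded for the $\ell^1$-norm, so wedge products of bounded cocycles are bounded. By Mineyev's theorem \cite{Mi}, every class in $H^k(\Gamma,\R)$ with $k\ge2$ has a bounded representative. We need representatives that are small on degenerate simplices. The construction imitates the straight simplices of the hyperboloid model.

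\begin{lemma}\label{straight}
Let $c$ be a bounded cocycle of degree $k\ge2$. There is a cochain $\beta$ of polynomial growth such that $c'=c+\delta\beta$ satisfies
$$
|c'(x_0,\dots,x_k)|\le C\exp\Big(-\tfrac14\max_{i\ne j}(x_i|x_j)_m\Big),
$$
where $m$ is any centre of $(x_0,x_1,x_2)$. If $k$ exceeds a constant depending only on $\Gamma$, then $c'=0$.
\end{lemma}

\begin{proof}
For a probability measure $\lambda=\sum\lambda_i\delta_{x_i}$ put
$$
\Phi_\lambda(b)=\log\sum_i\lambda_ie^{d(b,x_i)},\qquad Z_\lambda=\{b\in\Gamma:\Phi_\lambda(b)\le1+\min\Phi_\lambda\}.
$$
Let $f(\lambda)$ be the probability measure proportional to $(1+\min\Phi_\lambda-\Phi_\lambda)_+$.

If $b''$ is a rough midpoint of $b$ and $b'$, then (G1) gives $d(b'',x)\le\max\{d(b,x),d(b',x)\}-\frac12d(b,b')+C$ for all $x$. Hence the diameter of $Z_\lambda$ is bounded independently of $\lambda$ and $k$. If $(x_0|x_i)_b\ge\rho$ for all $i$, then moving $b$ a distance $\rho$ towards $x_0$ lowers every $d(b,x_i)$ by at least $\rho-C$. Hence $Z_\lambda$ lies in the finite set
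$$
Y=\{b:\ \min_i(x_0|x_i)_b\le C\}.
$$
By (G3), $Y$ has at most $C(1+r)$ points in any ball of radius $r$.

The map $f$ is equivariant, and it is Lipschitz on each simplex. Regard $c$ as a constant differential form on the affine space of finitely supported measures of mass one, and set
$$
c'(x_0,\dots,x_k)=k!\int_{[x_0,\dots,x_k]}f^*c .
$$
This vanishes for large $k$, since $f$ takes values in simplices of bounded dimension. By Stokes' theorem $c'-c=\delta\beta$, where $\beta$ is obtained by integrating $c$ over the linear homotopy from the identity to $f$.

On the part of a simplex where $\lambda_0$ is the largest weight, use the coordinates $u_i=\log(\lambda_i/\lambda_0)$, and similarly on the other parts. Put $p_i(b)=\lambda_ie^{d(b,x_i)-\Phi_\lambda(b)}$. At almost every $\lambda$, the differential $df$ is a combination, with bounded coefficients, of the forms
$$
d\big(\Phi_\lambda(b)-\Phi_\lambda(b_0)\big)=\sum_i\big(p_i(b)-p_i(b_0)\big)\,du_i,\qquad b\in Z_\lambda,
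$$
where $b_0$ minimizes $\Phi_\lambda$. If the set of vertices has diameter $\ell$, it follows that $\|\partial f/\partial u_i\|_1\le C\min(1,e^{u_i+\ell})$. The same bound holds for $\partial\lambda/\partial u_i$. Integrating over $u_i\le0$ gives $|\beta|\le C(1+\ell)^{k-1}$.

Likewise $f^*c$ is a bounded combination of the forms $\det[p_i(b_j)]_{i,j=0}^k\,du_1\cdots du_k$ with $b_j\in Z_\lambda$. Since $d(b_j,x_i)-d(b_0,x_i)=d(b_j,b_0)-2(b_j|x_i)_{b_0}$, we have
$$
\big|\det[p_i(b_j)]\big|\le C\,\Big|\det\big[e^{-2(b_j|x_i)_{b_0}}\big]\Big|\,\prod_ip_i(b_0).
$$
Put $\Delta(b)=\max_{i\ne j}(x_i|x_j)_b$. By (G1), two rows of the last matrix differ by $O(e^{-\Delta(b_0)})$. For fixed $b_0$ the product $\prod_i p_i(b_0)$ is the Jacobian of the diffeomorphism $u\mapsto(p_i(b_0))_i$ onto the open simplex, so its integral is $1/k!$. Therefore
$$
|c'(x_0,\dots,x_k)|\le C\sum_{b\in Y}e^{-\Delta(b)} .
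$$
By (G1), at least two of $x_0,x_1,x_2$ satisfy $(x_i|b)_m\le C$, that is, $(x_i|m)_b\ge d(b,m)-C$. Hence $\Delta(b)\ge d(b,m)-C$. As $\Delta$ is $1$-Lipschitz, also $\Delta(m)\le2\Delta(b)+C$. So $e^{-\Delta(b)}\le Ce^{-\Delta(m)/4}e^{-d(b,m)/2}$, and we sum over $Y$.
\end{proof}

\subsection{Variation of the multiplier}

For a cochain $c$ of polynomial growth and even degree $k\ge2$, put
$$
\varphi_c(a_0,\dots,a_k)=\sum_{x_0=e,\ x_1,\dots,x_k}c(x_0,\dots,x_k)\Tr\big(a_0(x_0,x_1)\cdots a_k(x_k,x_0)\big).
$$
By \eqref{RD} this converges absolutely on $\cS$. The summand is invariant under left translation, so any other vertex may be placed at $e$. If $c$ is a cocycle then $\varphi_c$ is a cyclic cocycle, as in \cite{CM,MM2}, and $\langle c,P\rangle=\varphi_c(P,\dots,P)$ defines a homomorphism on $K_0$. In degree zero we put $\langle1,P\rangle=\tr P$.

If $\beta$ has polynomial growth, then $\langle\delta\beta,P\rangle=0$. Indeed, by $P^2=P$ each face of $\delta\beta$ contributes a sum over $k$-gons, and rotating the $k$-gons changes the sign of that sum. Thus $\langle c,P\rangle=\langle c',P\rangle$ in Lemma \ref{straight}.

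Let $\omega$ be a bounded $2$-cocycle, and put $\sigma_t(g,h)=\sigma(g,h)e^{it\omega(e,g,gh)}$. In terms of our kernels, the product for $\sigma_t$ is
$$
(a\star_tb)(x,z)=\sum_ye^{it\omega(x,y,z)}a(x,y)b(y,z).
$$
It depends analytically on $t$ in each $\cS_\kappa$. So a projection $P\in\cS$ extends by functional calculus to an analytic family of $\star_t$-projections $P_t$, for small $t$.

The next identity is the higher St\v reda formula; compare \cite{PS} for $\Z^n$, and \cite{MM2,CY}. We include a proof, so as not to need an index theorem in the presence of torsion and a Dixmier--Douady class.

\begin{lemma}\label{streda}
For a bounded cocycle $c$ of even degree $k\ge0$,
$$
\frac d{dt}\langle c,P_t\rangle=-\frac{4i}{k+2}\,\langle\omega\wedge c,P_t\rangle,
$$
where the pairings are those of $\sigma_t$.
\end{lemma}

\begin{proof}
We may take $t=0$. Differentiation gives $\dot P=\dot PP+P\dot P+\Theta$, where $\Theta(x,z)=i\sum_y\omega(x,y,z)P(x,y)P(y,z)$. Hence $\tr\dot P=2\tr(P\dot P)=-2\tr(P\Theta)$, which is the case $k=0$.

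Let $k\ge2$ and $\epsilon=2P-1$. Multiplication of a kernel by $v_{xy}$ is a derivation. We use three copies of it. The first, $d$, takes values in the exterior algebra of $V$. The other two take values in two further, commuting, copies of $V$. Let $\eta=d\epsilon$, $\alpha$ and $\beta$ be the three images of $\epsilon$. Each anticommutes with $\epsilon$.

Let $\int$ denote $\tr$ composed with $c$ on the exterior algebra, and with $\omega$ on the other two copies when they occur. By invariance it is a graded trace, and $\varphi_c(a_0,\dots,a_k)=\int a_0\,da_1\cdots da_k$. Put
$$
I_c=\int\epsilon\eta^k=2^{k+1}\langle c,P\rangle,\qquad J_l=(-1)^l\int\epsilon\,\alpha\,\eta^l\beta\,\eta^{k-l}\quad(0\le l\le k).
$$
The trace property and the antisymmetry of $\omega$ give $J_l=J_{k-l}$. Expanding the wedge product, we find
$$
I_{\omega\wedge c}=\sum_l(k+1-l)J_l=\frac{k+2}2\sum_lJ_l .
$$
By cyclicity of $\varphi_c$, differentiating the entries and the product in $I_c$ gives
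$$
\dot I_c=(k+1)\int\dot\epsilon\,\eta^k+i\sum_{l=0}^{k-2}(k-1-l)\int\alpha\,\eta^l\,d\beta\,\eta^{k-1-l}.
$$
Conjugation by $\epsilon$ shows that only the parts of $\dot\epsilon$ and $d\beta$ that commute with $\epsilon$ contribute. Differentiating $\epsilon\star_t\epsilon=1$ and $\epsilon\beta+\beta\epsilon=0$, we see that these parts are $-\frac i2\epsilon\alpha\beta$ and $-\frac12\epsilon(\eta\beta+\beta\eta)$. So the first integral is $-\frac i2J_0$, and the others are $\frac12(J_l-J_{l+1})$. Altogether
$$
\dot I_c=-\frac i2\sum_{l=0}^kJ_l=-\frac{i}{k+2}\,I_{\omega\wedge c},
$$
which is the claim.
\end{proof}

\section{Traces of localized projections and Kadison constants}

We first describe the range of the trace on $K_0$ by a lattice of polynomials. We then show that the energy of a projection bounds its position in this lattice. The last subsection gives a lower bound for the trace in terms of the rate of decay alone.

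\subsection{Range of the trace on $K_0$}

Choose bounded cocycles $\omega_\theta$ depending linearly on $\theta\in H^2(\Gamma,\R)$ and representing $\theta$. We have $H^2(\Gamma,U(1))={\rm Hom}(H_2(\Gamma,\Z),U(1))$, and $H_2(\Gamma,\Z)$ is finitely generated. After multiplying the $u_g$ by phases we may therefore assume that
$$
\sigma=\sigma_0\,e^{2\pi i\omega_\theta}\qquad\text{with $\sigma_0$ rational.}
$$
For $x\in K_0(C^*_r(\Gamma,\sigma))$ define a function on $H^2(\Gamma,\R)$ by
\begin{equation}\label{hilb}
h_x(\theta+\theta')=\sum_{j\ge0}\frac{(-4\pi i)^j}{(j!)^2}\,\langle\omega_{\theta'}^{\wedge j},x\rangle .
\end{equation}
By Lemma \ref{straight} it is a polynomial whose degree is bounded in terms of $\Gamma$. The formulae of \cite[\S\S2.4, 2.5]{MM} are of this kind, in degrees one and two.

\begin{prop}\label{range}
We have $\tr x=h_x(\theta)$. The polynomials $h_x$ have rational coefficients with a common denominator. In particular, if $\sigma$ is rational, then the range of the trace on $K_0(C^*_r(\Gamma,\sigma))$ is a discrete subgroup of $\Q$.
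\end{prop}

\begin{proof}
Hyperbolic groups satisfy the Baum--Connes conjecture with coefficients \cite{La}, and they have cocompact classifying spaces for proper actions \cite{MS}. The trace takes rational values on the image of the assembly map \cite{Lu}. So for any hyperbolic group, $K_0$ of the reduced $C^*$-algebra is finitely generated and has rational traces.

A multiplier whose class has order $q$ is cohomologous to one with values in the $q$-th roots of unity. Its algebra is then a direct summand of $C^*_r(\widehat\Gamma)$, where $\widehat\Gamma$ is a central extension of $\Gamma$ by $\Z/q$, and the traces differ by the factor $q$. As $\widehat\Gamma$ is hyperbolic, the same two conclusions hold for every rational multiplier.

By \cite[\S1]{ELPW}, the Baum--Connes conjecture with coefficients has the following consequence. Given a homotopy of multipliers, the evaluation maps from the reduced twisted crossed product $C[0,1]\rtimes\Gamma$ to its fibres are isomorphisms on $K$-theory. Thus $K_0(C^*_r(\Gamma,\sigma))$ is finitely generated. Moreover, $x$ extends uniquely to a family of classes $x_t$ over the segment $\theta+t\theta'$. Near each $t$ this family is a difference of families of projections as in Lemma \ref{streda}. That lemma and Taylor's formula give $\tr x_1=h_x(\theta+\theta')$.

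Hence $h_x$ is rational on $H^2(\Gamma,\Q)$, and so it has rational coefficients. A finitely generated group of such polynomials has a common denominator.
\end{proof}

\subsection{Projections of bounded energy}

\begin{lemma}\label{pair}
For each bounded cocycle $c$ of even degree $k\ge2$ there is $C$ such that $|\langle c,P\rangle|\le C\,\cE(P)^{(k+1)/2}$ for all projections $P\in\cS$.
\end{lemma}

\begin{proof}
Let $A_\rho$ be the matrix on $\Gamma$ with entries $\|P(x,y)\|_\HS$ where $(x|y)_e\le\rho$, and $0$ elsewhere. By (G3),
$$
\|A_{\rho_0}\|_\HS^2=\sum_g\|P_g\|_\HS^2\ \#\{m:(e|g)_m\le\rho_0\}\le C\,\cE(P).
$$
Let $A^m$ be the translate of $A_{\rho_0}$ by $m$, and let $O_m=\{x:(e|x)_m\le\rho_0\}$. A centre $m$ of $(e,x,y)$ satisfies $|m|\le(x|y)_e+C$. So, entry by entry,
$$
A_\rho\le\sum_{r\le\rho+C}\ \sum_{m\in S_r}1_{O_m}A^m1_{O_m}.
$$
For fixed $r$ the sets $O_m$ have bounded overlap, by (G3). Hence the operator norm satisfies $\|A_\rho\|\le C(1+\rho)\,\cE(P)^{1/2}$.

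Now replace $c$ by the cocycle $c'$ of Lemma \ref{straight}. In the sum defining $\langle c',P\rangle$, translate each tuple so that $e$ is a centre of $(x_0,x_1,x_2)$. This gives
$$
|\langle c',P\rangle|\le C\sum_{\rho=1}^\infty e^{-\rho/4}\Tr\big(A_{\rho_0}^2A_\rho^{k-1}\big)\le C\sum_{\rho=1}^\infty e^{-\rho/4}\|A_{\rho_0}\|_\HS^2\|A_\rho\|^{k-1},
$$
and the lemma follows.
\end{proof}

\begin{thm}\label{count}
For every multiplier $\sigma$ there is $C$ such that, for all $B>0$, the trace takes at most $C(1+B)^C$ values on the projections $P\in\cS$ with $\cE(P)\le B$.
\end{thm}

\begin{proof}
We have $\tr P\le B$. By \eqref{hilb} and Lemma \ref{pair}, applied to finitely many cocycles, $h_{[P]}$ lies in a ball of radius $C(1+B)^C$ in a fixed finite-dimensional space. By Proposition \ref{range} it also lies in a fixed lattice.
\end{proof}

\subsection{A Kadison constant for each rate of decay}

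The next theorem assumes only that a weighted norm is finite, with no bound on its size. The proof is an analytic form of induction on the degree. It was suggested by the arguments that exclude zero divisors in hyperbolic group rings \cite{De} and in free probability \cite{MSW}.

\begin{thm}\label{kadison}
For each $\kappa>0$ there is $\varepsilon(\kappa)>0$, independent of $\sigma$, such that every nonzero projection $P$ with $\|P\|_\kappa<\infty$ has $\tr P\ge\varepsilon(\kappa)$.
\end{thm}

\begin{proof}
We may assume that $\kappa\le\frac12$. Let $\mathcal I$ be the set of nonzero $f\in W^*(\Gamma,\sigma)$ with $\|f\|_\kappa<\infty$ whose range projection has trace at most $\varepsilon$. If $\tr P\le\varepsilon$, the compression of $P$ by a suitable unit vector of $\cH$ belongs to $\mathcal I$. So it suffices to show that $\mathcal I$ is empty when $\varepsilon$ is small.

Fix a large number $L$. Let $m$ run over the points with $||m|-L|\le\rho_0$, and put
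$$
\chi_m(y)=\big(e^{-(e|y)_m}-e^{-\rho_0-1}\big)_+ .
$$
On the support of $\chi_m$ we have $d(m,y)=|y|-L+O(1)$. By (G3) and (G2), $\sum_m\chi_m(y)^2$ is at most $C$ everywhere and at least $C^{-1}$ for $|y|\ge L$. These constants do not depend on $L$. By (G1), $|\chi_m(x)-\chi_m(y)|\le C_Le^{-(x|y)_e}$.

Let $f\in\mathcal I$ have range projection $Q$, so that $Qf=f$ and $\|Q\|_0\le\sqrt\varepsilon$. Let $\gamma$ stand for either $\kappa/2$ or $\kappa$. By \eqref{RD},
\begin{equation}\label{small}
\|f\|_0\le\|Q\|_0\|f\|\le C\sqrt\varepsilon\,\|f\|_\gamma .
\end{equation}
Put $f^{(m)}=\big(\sum_x\chi_m(x)Q_xu_x\big)f$. Then
$$
f^{(m)}_y-\chi_m(y)f_y=\sum_xQ_x\big(\chi_m(x)-\chi_m(y)\big)f(x,y).
$$
Since $|y|=|x^{-1}y|-|x|+2(x|y)_e$ and $2\gamma\le1$, we have
$$
e^{\gamma|y|}e^{-(x|y)_e}\le e^{-\gamma|x|}e^{\gamma|x^{-1}y|}.
$$
So by \eqref{RD} the difference $f^{(m)}-\chi_mf$ has $\gamma$-norm at most $C_L\sqrt\varepsilon\,\|f\|_\gamma$. By \eqref{small}, the same bound holds for the part of $f$ in the ball of radius $L$. If $\varepsilon$ is small in terms of $L$ and $\kappa$, it follows that
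\begin{equation}\label{shift}
C^{-1}e^{-2\gamma L}\|f\|_\gamma^2\le\sum_m\|u_m^*f^{(m)}\|_\gamma^2\le Ce^{-2\gamma L}\|f\|_\gamma^2,
\end{equation}
with $C$ independent of $L$.

Each $u_m^*f^{(m)}$ vanishes on the kernel of $f$, so it is zero or lies in $\mathcal I$. By \eqref{shift}, one of these elements $f'\in\mathcal I$ satisfies
$$
\frac{\|f'\|_\kappa}{\|f'\|_{\kappa/2}}\le Ce^{-\kappa L/2}\,\frac{\|f\|_\kappa}{\|f\|_{\kappa/2}} .
$$
Choose $L$ with $Ce^{-\kappa L/2}\le\frac12$, and then choose $\varepsilon$. The ratio is at least $1$ on $\mathcal I$ and can always be halved. So $\mathcal I$ is empty.
\end{proof}

\section{Applications to the spectrum of projectively periodic elliptic operators}

From now on $D$ is as in Section \ref{setting} and $\sigma$ is arbitrary.

\subsection{Continuation of the resolvent}

Let $\cB$ be the Banach space of functions $a:\Gamma\to B(\cH)$ with
$$
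\|a\|_\cB=\sup_{r}\ e^{-r/4}(1+r)^{s+1}\Big(\sum_{g\in S_r}\|a_g\|^2\Big)^{1/2}<\infty .
$$
Its elements define kernels $a(x,y)$ as before, though not bounded operators. Left and right translation by $g$ have norm at most $Ce^{|g|/2}$ on $\cB$. Thus multiplication by $G=R(i\Lambda)$ is bounded on either side. We write $\zeta=z-i\Lambda$.

\begin{lemma}\label{ae}
The map $z\mapsto R(z)$ is holomorphic from the upper half-plane to $\cB$. For almost every $E\in\R$ we have $\liminf_{y\downarrow0}\|R(E+iy)\|_\cB<\infty$.
\end{lemma}

\begin{proof}
We have $R(z)=\sum_{j<k}\zeta^jG^{j+1}+\zeta^kG^kR(z)$, so it suffices to treat $G^kR(z)$ for large $k$. Let $A$ be a bounded Borel set, and let $a$ be the part of $P_A$ supported in $S_r$. By \eqref{RD},
$$
\|a\|_0^2=\tr(a^*P_A)\le\|a\|\,\nu(A)\le C(1+r)^s\|a\|_0\,\nu(A).
$$
Hence $\|P_A\|_{-1/8}\le C\nu(A)$. The Hilbert space with norm $\|\cdot\|_{-1/8}$ embeds continuously in $\cB$. By Lemma \ref{ell}, $G^kR(z)$ is the Cauchy transform of a measure of finite variation with values in this Hilbert space. This gives holomorphy.

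Kolmogorov's inequality says that the Cauchy transform $F$ of a complex measure $\mu$ satisfies $\int_I|F(E+iy)|^{1/2}dE\le C_I\|\mu\|^{1/2}$ for bounded intervals $I$ and all $y>0$. It extends to Hilbert space valued measures by pairing with a Gaussian vector and averaging. Fatou's lemma finishes the proof.
\end{proof}

We now write down equations for $R(z)$. The resolvent identity shows that $a=R(z)$ satisfies
\begin{equation}\label{head}
a=G+\zeta G^2+\zeta^2GaG .
\end{equation}
For each $g$ let $m$ be a rough midpoint of $e$ and $g$, given by (G2). The function $x\mapsto e^{-(x|g)_m}$ is at least $e^{-\rho_0}$ at $e$, and it is $O(e^{-|g|/2})$ at $g$. So for $|g|\ge r_0$, with $r_0$ large, a multiple $\chi_g$ of it satisfies
$$
\chi_g(e)-\chi_g(g)=1,\qquad |\chi_g(x)-\chi_g(y)|\le Ce^{-(x|y)_m}\le Ce^{d(x,y)-d(y,m)} .
$$
Define
$$
\cQ(a,a')_g=\sum_{x,y}a(e,x)\big(\chi_g(x)-\chi_g(y)\big)G(x,y)\,a'(y,g)\qquad(|g|\ge r_0).
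$$
Since $1+\zeta R(z)=(1-\zeta G)^{-1}$, we have $[\chi_g,R]=(1+\zeta R)[\chi_g,G](1+\zeta R)$. The $(e,g)$ entry of this identity says that $a=R(z)$ satisfies
\begin{equation}\label{tail}
a_g=\cQ(1+\zeta a,1+\zeta a)_g\qquad(|g|\ge r_0).
\end{equation}

\begin{lemma}\label{quad}
For $L\ge r_0$, the restriction of $\cQ(a,a')$ to $\{|g|\ge L\}$ has norm at most $CL^{-1}\|a\|_\cB\|a'\|_\cB$.
\end{lemma}

\begin{proof}
Suppose that both norms are $1$. Let $f$ be the convolution of $\|a_g\|$ with $e^{|g|}\|G_g\|$. Then $\|f\|_\cB\le C$, and
$$
\|\cQ(a,a')_g\|\le C\sum_yf(y)\,\|a'_{y^{-1}g}\|\,e^{-d(y,m)} .
$$
If $g\in S_r$, $y\in S_k$ and $y^{-1}g\in S_l$, then $d(y,m)\ge j-C$, where $j=\max(|k-r/2|,|l-r/2|)$. By \eqref{RD}, the $\ell^2$-norm of $\cQ(a,a')$ on $S_r$ is therefore at most
$$
C\sum_{k,l}e^{-j}\,e^{(k+l)/4}(1+k)^{-1}(1+l)^{-s-1}.
$$
Here $k+l\le r+2j$, and both $(1+k)^{-1}$ and $(1+l)^{-1}$ are at most $C(1+j)/(1+r)$. So the sum is at most $Ce^{r/4}(1+r)^{-s-2}$.
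\end{proof}

Let $\Sigma$ be the set of real $E$ such that $\|R(z)\|_\cB\to\infty$ as $z\to E$ in the upper half-plane.

\begin{thm}\label{cont}
The set $\Sigma$ is closed and has measure zero. For each real $E\notin\Sigma$ there are an integer $n\ge1$ and a $\cB$-valued function $F$, holomorphic near $0$, such that
$$
R(z)=F\big((z-E)^{1/n}\big)
$$
for all $z$ near $E$ in the upper half-plane.
\end{thm}

\begin{proof}
Let $X\subset\C\times\cB$ be the closed set of solutions $(\zeta,a)$ of \eqref{head} and \eqref{tail}. Let $\Psi(\zeta,a)$ be the right side of \eqref{head} for $|g|<L$, and the right side of \eqref{tail} for $|g|\ge L$. Then $a=\Psi(\zeta,a)$ on $X$.

The first part of $\Psi$ is affine in $a$. Its linear part is a norm convergent sum of maps $a\mapsto G_ga_hG_{g'}$, each of which is compact because $G_g$ and $G_{g'}$ are. On any given ball, Lemma \ref{quad} makes the second part $\frac12$-Lipschitz in $a$ once $L$ is large. This has two consequences. First, every bounded sequence in $X$ has a convergent subsequence. Second, $1-\partial_a\Psi$ is Fredholm. By the implicit function theorem, $X$ is thus locally an analytic subset of a finite-dimensional complex submanifold of $\C\times\cB$.

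Let $X_1$ be the closure of the set of points at which $X$ has dimension one. Locally it is a finite union of irreducible analytic curves. We claim that it contains the graph of $R$.

To see this, let $\mathcal L(z)$ be the derivative in $a$ of the whole system \eqref{head}, \eqref{tail} at $a=R(z)$. Near a point $z_0$, let $\pi$ be a projection onto the range of $1-\partial_a\Psi$ at $z_0$. The kernels of $\pi(1-\partial_a\Psi)$ form a holomorphic bundle of finite rank, which contains $\ker\mathcal L(z)$. So the set of $z$ at which $\mathcal L(z)$ fails to be injective is an analytic subset of the upper half-plane. It does not contain $i\Lambda$, because there \eqref{head} reads $a=G$. Hence it is discrete. At all other points of the graph the tangent space of $X$ is one-dimensional, and the claim follows.

Now let $E\notin\Sigma$. There are points $z_j\to E$ in the upper half-plane for which $R(z_j)$ is bounded, and we may assume that it converges. Near the limit point, $X_1$ is a finite union of branches that meet only at that point. One branch contains infinitely many of our points, so $z$ is not constant on it. It therefore has a parametrization $z=E+t^n$, $a=F(t)$. For large $j$, the graph of $R$ stays on this branch near $z_j$. So $R(z)=F((z-E)^{1/n})$ near $z_j$, for one determination of the root. By the identity theorem this holds on a half-disc centred at $E$.

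In particular $R$ is bounded on a half-disc at $E$, so $\Sigma$ is closed. It has measure zero by Lemma \ref{ae}.
\end{proof}

\subsection{Isolated parts of measure zero}

We use two facts about the logarithmic capacity of an infinite compact set $K\subset\R$; see \cite[\S5.5]{Ra}. If the capacity is zero, there are monic polynomials $q_d$ of degree $d$, with zeros in $K$, such that $\sup_K|q_d|^{1/d}\to0$. If it is positive, the Bernstein--Walsh inequality gives $\sup_\cC|p|\le e^{C\deg p}\sup_K|p|$ for every polynomial $p$, on any fixed compact set $\cC$.

Let $K$ be an isolated part, with $\kappa$ and $\cC$ as in Lemma \ref{ell}. Write $\|a\|_{\ge r}$ for the $\|\cdot\|_0$-norm of the part of $a$ supported in $\{|g|\ge r\}$. For a Borel set $A\subset K$ and a polynomial $p$, that lemma gives
\begin{equation}\label{approx}
\|P_A\|_{\ge r}\le\|1_A-p\|_{L^2(K,\nu)}+Ce^{-\kappa r}\sup_\cC|p| .
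\end{equation}

\begin{prop}\label{polar}
An isolated part $K$ of capacity zero is finite.
\end{prop}

\begin{proof}
Suppose that $K$ is infinite. Let $A\ne\emptyset$ be open and closed in $K$. Choose a contour $\cC'$, disjoint from $\cC$, that encloses $A$ and not $K\setminus A$. Let $\delta>0$ be its distance from $K$. Choose $N>1$ such that $|z-\lambda|\le N\delta$ for all $z\in\cC$ and $\lambda\in K$. Choose $q=q_d$ with $\sup_K|q|\le(\delta/N)^d$. The polynomials
$$
p_j(\lambda)=\frac1{2\pi i}\int_{\cC'}\Big(1-\frac{q(\lambda)^j}{q(z)^j}\Big)\frac{dz}{z-\lambda}
$$
satisfy $\sup_K|1_A-p_j|\le C_AN^{-dj}$ and $\sup_\cC|p_j|\le C_AN^{dj}$. Optimizing \eqref{approx} over $j$ gives $\|P_A\|_{\ge r}\le C_Ae^{-\kappa r/2}$.

The constant depends on $A$, but the rate does not. By Theorem \ref{kadison}, $\nu(A)\ge\varepsilon(\kappa/3)$. An infinite totally disconnected compact set contains arbitrarily many disjoint sets $A$ of this kind. This contradicts $\nu(K)<\infty$.
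\end{proof}

When the capacity is positive, we look for a window of weight $O(1/L)$ that is resolved by a polynomial of degree $L$.

\begin{lemma}\label{cheb}
Let $K$ be an infinite isolated part and $L\ge1$ an integer. There are a polynomial $T$ of degree $L$ and a point $w=E+iy$, with $E\in K$ and $y>0$, such that
$$
\sup_K|T|=1,\qquad|T(w)|=2,\qquad\int_K\frac{y^2}{|\lambda-w|^2}\,d\nu(\lambda)\le\frac{8\nu(K)}L .
$$
\end{lemma}

\begin{proof}
Let $T$ be the Chebyshev polynomial of $K$, normalized by $\sup_K|T|=1$. By the alternation theorem, its zeros $t_1<\dots<t_L$ cut $\R$ into intervals $I_0,\dots,I_L$, each containing a point $E_j\in K$ with $|T(E_j)|=1$. Choose $w_j=E_j+iy_j$ with $|T(w_j)|=2$. Then $\prod_k(1+y_j^2/(E_j-t_k)^2)=4$, so $\sum_ky_j^2/(E_j-t_k)^2\le3$.

Hence the numbers $a_{jk}=\sup_{\lambda\in I_k}y_j^2/|\lambda-w_j|^2$ satisfy $\sum_ka_{jk}\le4$. They decrease as $k$ moves away from $j$ in either direction. It follows that $\sum_ka_{jk}\nu(I_k)\le4M_j$, where $M_j$ is the largest average of $\nu(I_k)$ over an interval of indices containing $j$. The maximal inequality $\#\{j:M_j>t\}\le2\nu(K)/t$ provides an index $j$ with $M_j\le2\nu(K)/L$. Take $w=w_j$.
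\end{proof}

\begin{prop}\label{null}
An isolated part $K$ of positive capacity has positive Lebesgue measure.
\end{prop}

\begin{proof}
Suppose that $K$ has measure zero. Take $T$ and $w$ from Lemma \ref{cheb}. No constant below depends on $L$. The function $b(\lambda)=(\lambda-\bar w)/(\lambda-w)$ maps $\R$ into the unit circle, and $b(E)=-1$. Since $|b-1|=2y/|\lambda-w|$, the measure
$$
\mu=L\,b_*\big(|b-1|^2\,\nu|_K\big)
$$
has mass at most $32\nu(K)$. Its support is the null set $b(K)$.

On the circle, distances and measures of sets refer to arc length. Let $\cG$ be the set of points of the left half-circle at which the maximal function of $\mu$ is at most $C_1$. We fix $C_1$ so that $\cG$ omits measure at most $\frac1{10}$ from the half-circle. For $0<\eta\le1$, let $\cG_\eta$ consist of the points of $\cG$ at distance at least $\eta$ from $b(K)$.

\emph{Step 1.} Let $J$ be an arc of the left half-circle with both endpoints in $\cG_\eta$, and put $A=K\cap b^{-1}(J)$. This is an isolated part, so $P_A\in\cS$. We claim that
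\begin{equation}\label{energy}
\tr P_A\le C/L,\qquad\cE(P_A)\le C\log^2(2/\eta).
\end{equation}
The first bound holds because $|b-1|^2\ge2$ on $A$.

For the second, write $1_J(\xi)=(\xi-1)\psi(\xi)$. Let $\psi_n$ be the convolution of $\psi$ with a Jackson kernel of degree at most $n$; this kernel is even, nonnegative and bounded by $Cn(1+n|t|)^{-4}$. Then
$$
|\psi-\psi_n|(\xi)\le C\big(1+n\dist(\xi,\partial J)\big)^{-2}.
$$
The function $b_j=1+(b-1)\big(1-(T/T(w))^j\big)$ is a polynomial of degree less than $jL$, and $|b-b_j|\le2^{-j}|b-1|$ on $K$. Write $(b-1)\psi_n(b)$ in terms of powers of $b$ and $\bar b$, and replace these by $b_j$ and $\bar b_j$, with $j=\lceil4\log_2(n+1)\rceil$. On $K$ this changes the function by at most $Cn^{-2}|b-1|$. We obtain a polynomial $p_n$ of degree at most $CLn\log(n+1)$, with $\sup_K|p_n|\le C$ and
$$
\|1_A-p_n\|^2_{L^2(K,\nu)}\le\frac CL\int\frac{d\mu(\xi)}{(1+n\dist(\xi,\partial J))^{4}}\le\frac{C}{Ln\,(1+n\eta)^{3}} .
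$$
The last inequality uses that the endpoints lie in $\cG_\eta$.

Put $r_n=C_2Ln\log(n+1)$, with $C_2$ large. For $r\ge r_n$, \eqref{approx} and the Bernstein--Walsh inequality give
$$
\|P_A\|_{\ge r}^2\le\frac{C}{Ln\,(1+n\eta)^{3}}+Ce^{-\kappa r}.
$$
For $r<r_1$ we use $\|P_A\|^2_{\ge r}\le\tr P_A$. Thus
$$
\cE(P_A)\le2\sum_{r=0}^\infty\|P_A\|^2_{\ge r}\le C+C\sum_{n=1}^\infty\frac{\log(n+1)}{n\,(1+n\eta)^3},
$$
which proves \eqref{energy}.

\emph{Step 2.} Consider the components of the complement of $b(K)$ in the half-circle that meet $\cG_\eta$, and pick a point of $\cG_\eta$ in each. The arcs from the first of these points to the others give projections with strictly increasing traces. By \eqref{energy} and Theorem \ref{count}, there are at most $C\log^C(2/\eta)$ such components. Therefore, for $\eta\le\frac12$, the set $\cG_\eta\setminus\cG_{2\eta}$ has measure at most $C\eta\log^C(2/\eta)$.

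Sum this over dyadic $\eta$, and recall that $b(K)$ is null. We find $\eta_0>0$, independent of $L$, such that $\cG\setminus\cG_{\eta_0}$ has measure at most $\frac1{10}$. So $\cG_{\eta_0}$ has points on both sides of $-1\in b(K)$. The arc between two such points gives a projection with
$$
0<\tr P_A\le C/L,\qquad\cE(P_A)\le C.
$$
As $L\to\infty$ we get infinitely many values of the trace at bounded energy. This contradicts Theorem \ref{count}.
\end{proof}

\subsection{Absence of Cantor spectrum}

\begin{thm}\label{main}
Let $\Gamma$ be a non-elementary word hyperbolic group and $\sigma$ any multiplier on $\Gamma$. Let $D$ be a self-adjoint elliptic differential operator commuting with a cocompact $(\Gamma,\bar\sigma)$-action, as in Section \ref{setting}.
\begin{itemize}
\item[\rm(a)] There is a closed set $\Sigma$ of measure zero such that, in $\R\setminus\Sigma$, the spectrum of $D$ is a locally finite union of nondegenerate intervals and is purely absolutely continuous.
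\item[\rm(b)] Every isolated part of $\spec(D)$ is finite or contains a nondegenerate interval. In particular, no compact interval meets $\spec(D)$ in a Cantor set.
\item[\rm(c)] If $\sigma$ is rational, every bounded interval meets only finitely many gaps.
\end{itemize}
\end{thm}

\begin{proof}
(a) Let $E\notin\Sigma$. By Theorem \ref{cont}, $1_\cF R(z)1_\cF$ extends continuously to the real axis near $E$. The translates of $\cH$ span the whole space. So the spectrum near $E$ is purely absolutely continuous, and it is the support of
$$
E'\longmapsto{\rm Im}\ 1_\cF R(E'+i0)1_\cF .
$$
On each side of $E$ this function is a convergent power series in $|E'-E|^{1/n}$. On a small open interval ending at $E$ it therefore vanishes either identically or nowhere. This proves (a).

(b) Let $K$ be an isolated part that contains no nondegenerate interval. By (a) it lies in $\Sigma$, so it has measure zero. By Proposition \ref{null} it has capacity zero, and by Proposition \ref{polar} it is finite. If a compact interval met the spectrum in a Cantor set, the portion between two gaps of that set would be an infinite isolated part without intervals.

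(c) The spectrum between two different gaps is a nonempty isolated part. By Lemma \ref{ell} and Proposition \ref{range}, its $\nu$-measure is at least a fixed positive constant, while $\nu$ is finite on bounded sets. This is the argument of \cite{BS}.
\end{proof}

\begin{cor}
The Generalized Ten Dry Martini conjecture \cite[Conjecture 2]{MM} fails for every cocompact Fuchsian group and every irrational multiplier: no invariant self-adjoint elliptic operator on the hyperbolic plane has Cantor spectrum. The same holds for cocompact lattices acting on real and complex hyperbolic spaces of any real dimension at least two.
\end{cor}

Ellipticity entered only through Lemma \ref{ell}. So Theorem \ref{main} also holds for self-adjoint matrices over the twisted group ring, such as Harper operators. In that form it is false for $\Z^2$, where the almost Mathieu operator has Cantor spectrum \cite{AJ}.

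Our proof does not describe the spectrum near the points of $\Sigma$, where the resolvent kernel is unbounded. Such points do occur, for instance at the Landau levels of the hyperbolic plane. We leave the following question open.

\begin{conj}
The set $\Sigma$ is discrete, and part {\rm(c)} of Theorem \ref{main} holds for every multiplier.
\end{conj}

\end{document}
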